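\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vC}{\operatorname{vC}}
\newcommand{\FF}{\mathrm{FF}}
\newcommand{\CV}{\mathrm{CV}}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\ovt}{\,\overline{\otimes}\,}

\begin{document}

\title{Connes' rigidity conjecture for automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
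We show that for $n\geq 9$ the property (T) group $\Aut(F_n)$ satisfies Connes' rigidity conjecture. Every isomorphism between $L(\Aut(F_n))$ and the von Neumann algebra of an arbitrary countable group is given by a group isomorphism, a character and a unitary conjugation. We also show that this II$_1$ factor has trivial fundamental group and an outer automorphism group of order two. The proof uses an amenable boundary of $\Aut(F_n)$ to produce commuting subgroups of the unknown group, and then recovers the group basis from relations among Nielsen transformations.
\end{abstract}

\maketitle

\section{Introduction}

Given a countable group $\Gamma$, its von Neumann algebra $L\Gamma$ is generated by the unitaries $u_g$ of the left regular representation. It is a II$_1$ factor when $\Gamma$ is nontrivial and icc. Connes' rigidity conjecture \cite{Co82} predicted that an icc group with property (T) is determined by this factor.

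Boundary theory was proposed early on as an approach to this problem. As Das and Peterson recall, a suggestion of Connes to this effect motivated their Poisson boundaries of II$_1$ factors \cite{DP22}. The basic objects there are hyperstates, which are extensions of the trace to a larger algebra, such as the crossed product by a boundary action. Hyperstates on boundaries also underlie the solidity and proper proximality arguments of \cite{Oz04,CS13,BIP21}.

The first groups that are determined by their factors were found by Ioana, Popa and Vaes \cite{IPV13}, and the first with property (T) by Chifan, Ioana, Osin and Sun \cite{CIOS23}. The conjecture is now known to fail in general, by examples of OpenAI and of Zhou (see \cite{Zh26}), so the problem is to decide it for the classical property (T) groups. Recent preprints treat lattices \cite{OAI1} and mapping class groups \cite{CFS26}.

The goal of this article is to treat the automorphism groups of free groups. The group $\Aut(F_n)$ has property (T) for $n=5$ by \cite{KNO19}, for $n\geq 6$ by \cite{KKN21}, and for $n=4$ by \cite{Ni20}.

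\begin{thma}[Theorem \ref{thm:main} below]\label{thma:A}
Let $n\geq 9$, let $\Lambda$ be a countable group with canonical unitaries $v_s$, and let $\theta:L(\Aut(F_n))\to L\Lambda$ be a $*$-isomorphism. Then there are an isomorphism $\delta:\Aut(F_n)\to\Lambda$, a character $\chi$ of $\Aut(F_n)$ and a unitary $w\in L\Lambda$ such that
\[
\theta(u_g)=\chi(g)\,w v_{\delta(g)}w^*,\qquad g\in\Aut(F_n).
\]
\end{thma}

Unlike lattices in simple groups and mapping class groups of closed surfaces, $\Aut(F_n)$ has a free normal subgroup. The corresponding regular subfactor $LF_n$ is very flexible, and by \cite{OAI2} it does not even remember $n$. Theorem~\ref{thma:A} shows that the ambient factor nevertheless singles out the group $F_n$ inside it. We also compute the symmetry groups of the factor.

\begin{thma}[Corollary \ref{cor:sym} below]\label{thma:B}
For $n\geq 9$ the fundamental group of $L(\Aut(F_n))$ is trivial, and $\Out(L(\Aut(F_n)))\cong\mathbb Z/2\mathbb Z$.
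\end{thma}

The proofs need an integer $k$ such that $\Aut(F_k)$ has property (T) and $n\geq 2k+1$. Using \cite{KNO19} in place of \cite{Ni20} gives both theorems for $n\geq 11$. We do not treat the ranks $n\leq 8$.

We first construct a boundary on which $\Aut(F_n)$ acts amenably. It is built from the boundary of the free factor graph \cite{BR15}, which is amenable for $\Out(F_n)$ \cite{BGH22,GHL22}, together with a limiting base point that accounts for the inner automorphisms. A hyperstate argument then shows that commuting subalgebras are reducible (Theorem~\ref{thm:reducible}). Applying this to the comultiplication of $\Lambda$, we find an infinite subgroup of $\Lambda$ that sits inside a centralizer in $\Aut(F_n)$ (Corollary~\ref{cor:seed}). From this one subgroup we deduce that groups of Nielsen transformations and of inner automorphisms are closely enclosed by subgroups of $\Lambda$ (Theorem~\ref{thm:envelopes}). Finally, a relation $g_1g_2=g_3$ among three such groups forces the $\Lambda$-Fourier coefficients of $u_{g_1}$ to concentrate (Lemma~\ref{lem:three}), and a dimension count spreads this concentration to the whole group.

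We borrow several ideas. The comultiplication and the height criterion come from \cite{IPV13}, and the passage to commuting subgroups is Ioana's ultrapower technique \cite{Io12,DHI19}. The projections of Section~\ref{sec:proj} go back to \cite{HPV13}. From Chifan, Flood and Suzuki \cite{CFS26} we take the use of these projections along chains of commuting subgroups, the algebra $\PP$ of Section~\ref{sec:heights}, and the idea of bounding a trace by orthogonality of translates. Playing commuting subgroups against the free factor graph is modeled on the measure equivalence rigidity of $\Out(F_n)$ due to Guirardel and Horbez \cite{GH21}. In contrast with \cite{CFS26,GH21}, we do not reconstruct a complex on which the group acts. We end with an appendix containing the facts that we need about subgroups of $\Aut(F_n)$.

\section{Intertwining projections}\label{sec:proj}

Throughout, $F=F_n$ and $\Gamma=\Aut(F)$. Free factors are nontrivial. We write $\iota_w$ for conjugation by $w$, and $\Inn(X)=\{\iota_w\mid w\in X\}$. If $F=U*B$, then $\Aut(U)$ is the subgroup of $\Gamma$ that preserves $U$ and fixes $B$ pointwise. Stabilizers are denoted by subscripts. For a subgroup $K$ of a given group, $C(K)$ is its centralizer and $\vC(K)$ is the group of elements that commute with some finite index subgroup of $K$. We say that $K$ is \emph{relatively icc} if $\vC(K)$ is trivial.

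Let $G$ be a countable group and $\HH$ a right $LG$-module of finite dimension. Set $\rho_g\xi=\xi u_g^*$, and let $P\subset\rho(G)'$ be a unital von Neumann subalgebra. For $H\leq G$, the canonical trace on $\rho(H)'$ is $\Tr_H=\Tr_G\circ S_H$, where
\[
S_H(T)=\sum_{gH\in G/H}\rho_gT\rho_g^*,\qquad T\in\rho(H)'_+ .
\]

\begin{defn}
We let $z(P,H)$ be the join of the supports of all positive $T\in P'\cap\rho(H)'$ with $\Tr_H(T)<\infty$.
\end{defn}

The range of $z(P,H)$ is the closed span of the $P$-$LH$ subbimodules of finite right dimension. Thus $z(P,H)\neq0$ if and only if $P\prec LH$ in the sense of Popa \cite{Po06}. The projection $z(P,H)$ is central in $P'\cap\rho(H)'$ and decreasing in $P$. We have $\rho_gz(P,H)\rho_g^*=z(P,gHg^{-1})$, and $uz(P,H)u^*=z(uPu^*,H)$ for unitaries $u\in\rho(G)'$. The following lemma is a variant of \cite[Lemma 2.3]{CFS26}.

\begin{lem}\label{lem:z}
\begin{enumerate}
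\item $z(P,H)z(P,H')=z(P,H\cap H')$ for all $H,H'\leq G$.
\item $z(P,H)$ does not change if $H$ is replaced by a finite index subgroup. If $P$ is generated by a group of unitaries, the same holds for that group.
\item Let $\mathcal D$ be a countable $G$-set. If $f_d\in P'$, $d\in\mathcal D$, are projections such that $\rho_gf_d\rho_g^*=f_{gd}$ and $\sum_df_d$ is bounded, then $f_d\leq z(P,G_d)$.
\end{enumerate}
\end{lem}

\begin{proof}
If $T$ is as in the definition, then $S_H(T)$ is affiliated with $P'\cap\rho(G)'$. Cutting $T$ by spectral projections of $S_H(T)$, we see that it suffices to use those $T$ for which $S_H(T)$ is bounded.

Write $z,z',z''$ for the projections of $H$, $H'$ and $H''=H\cap H'$. If $R$ is such an operator for $H''$, then $\sum_{h\in H/H''}\rho_hR\rho_h^*$ is one for $H$ and dominates $R$. Hence $z''\leq z\wedge z'$. If $T,T'$ are such operators for $H,H'$, then
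\[
S_{H''}(TT'T)=S_H\Big(T\sum_{h\in H/H''}\rho_hT'\rho_h^*\;T\Big)\leq\|S_{H'}(T')\|\,S_H(T^2),
\]
so $TT'$ has range in $z''\HH$. For $\eta\in(z'-z'')\HH$ we therefore have $T\eta\in z''\HH$, and so $\langle T\eta,\eta\rangle=0$. Thus $z\eta=0$, which proves (1).

For (2), note that $\Tr_{H_0}=[H:H_0]\Tr_H$ on $\rho(H)'_+$ when $H_0\leq H$. For the second statement we sum the finitely many conjugates of $T$. For (3), $S_{G_d}(f_d)$ is bounded.
\end{proof}

By (1), for fixed $P$ the projections $z(P,H)$ commute. We may view any countable family of them as indicator functions on a measure space, and we will speak of the points of this space.

\begin{lem}\label{lem:tree}
If $P$ is a II$_1$ factor with property (T), and $H\leq G$ acts on a tree without inversions and with finitely many orbits of edges, then $z(P,H)=\bigvee_vz(P,H_v)$, where $v$ ranges over the vertices.
\end{lem}

\begin{proof}
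Otherwise the difference dominates a nonzero projection of finite trace in $P'\cap\rho(H)'$. Its range gives an embedding of $P$ into an amplification of $LH$ that intertwines into no vertex algebra. However, a property (T) subfactor of an amplification of an amalgamated free product, or of an HNN extension, intertwines into a vertex algebra \cite{IPP08,FV12}. Induction on the number of edge orbits gives a contradiction.
\end{proof}

\section{Boundaries}

\subsection{A boundary for \texorpdfstring{$\Aut(F_n)$}{Aut(Fn)}}

Let $\overline{\CV}=\CV\cup\partial\CV$ be the compactification of Outer space by projective translation length functions. A tree $T\in\partial\CV$ is \emph{arational} if every proper free factor acts freely and simplicially on its minimal subtree. Let $L(T)$ denote the dual lamination of $T$ \cite{CHL08}. The boundary $\partial\FF$ of the free factor graph is the quotient of the space of arational trees by the relation $L(T)=L(T')$ \cite{BR15}. The action of $\Out(F)$ on $\partial\FF$ is amenable for every quasi-invariant measure \cite{BGH22,GHL22}. We set
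\[
Y=\partial\FF\times\{\text{nonempty finite subsets of }\partial F\}.
\]

For $g\in\Gamma$ let $S_g$ be the Cayley tree of the image under $g$ of a fixed basis. We associate to $g$ the following data:
\begin{itemize}
\item its class in the one-point compactification $\Out(F)\cup\{\infty\}$;
\item the points $S_{gh}\in\overline{\CV}$, for $h\in\Gamma$;
\item the closed sets $g(D)$, in the Hausdorff topology, for $D\subset\partial F$ nonempty and clopen.
\end{itemize}
This maps $\Gamma$ into a compact metrizable space $\Omega$, on which left and right translations extend to commuting actions. We let $\partial\Gamma$ be the set of points in the closure of the image whose first coordinate is $\infty$.

\begin{prop}\label{prop:Psi}
There are a countable $\Gamma$-set $\mathcal C$ and a universally measurable map $\Psi:\partial\Gamma\to\mathcal C\sqcup Y$ such that $\Psi(gxh)=g\Psi(x)$ for $g,h\in\Gamma$. The stabilizer of each point of $\mathcal C$ virtually fixes the conjugacy class of a proper free factor.
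\end{prop}

\begin{proof}
Let $x=\lim g_l\in\partial\Gamma$ and $T=\lim S_{g_l}\in\partial\CV$. Replacing $x$ by $xh$ replaces the length function of $T$ by a bi-Lipschitz equivalent one. This does not change $L(T)$. It also does not change which of the three cases below occurs, since a free action of a finitely generated free group is simplicial exactly when its translation lengths are bounded away from zero.

Suppose first that some nontrivial element of a proper free factor is elliptic in $T$. We let $\Psi(x)$ be the set of all elliptic conjugacy classes. Only countably many such sets occur, since $T$ has finitely many conjugacy classes of point stabilizers and these are finitely generated \cite{GL95}. No fully irreducible automorphism preserves $\Psi(x)$. Indeed, its iterates send $T$ to its attracting tree \cite{LL03}, which is arational, and every class in $\Psi(x)$ would be elliptic there. By \cite{HM20,Ho16} the stabilizer of $\Psi(x)$ then virtually fixes the class of a proper free factor.

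Suppose next that all proper free factors act freely, but not all simplicially. We let $\Psi(x)$ be the set of conjugacy classes of the minimal free factors that do not act simplicially. These act with dense orbits on their minimal subtrees, and by a theorem of Reynolds they form finitely many classes (\cite{Re12}, see also \cite{Ho16}). The values of $\Psi$ in these two cases make up $\mathcal C$.

Suppose finally that $T$ is arational, so that it has dense orbits. Let $\widehat T$ be the union of its completion and its ends, with the observers' topology. This space is compact, Hausdorff and connected. There is a continuous equivariant surjection $Q:\partial F\to\widehat T$ that identifies two distinct points exactly when they form a leaf of $L(T)$ \cite{LL03,CHL07,CHL08}.

Rescale the trees $S_{g_l}$ so that they converge to $T$. Their edge lengths then tend to $0$. Let $T_\omega\supset T$ be their ultralimit, and let $\pi$ be the projection of $T_\omega$ and its ends onto $\widehat T$. A sequence $(\xi_l)$ in $\partial F$ defines an end of $T_\omega$, and we claim that
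\begin{equation}\label{eq:Q}
\pi((\xi_l))=Q(\xi)\qquad\text{whenever }\xi_l\to\xi .
\end{equation}
Fix $o\in T$ and $\varepsilon>0$. By \cite{LL03}, after moving $o$ by less than $\varepsilon$ we can find a basis $\mathcal B$ with $\sum_{b\in\mathcal B}d(o,bo)<\varepsilon$. The orbit maps from the Cayley tree of $\mathcal B$ to $T$, and to almost all $S_{g_l}$, then have backtracking at most $\varepsilon$. Hence for each prefix $w$ of $\xi$ in this basis, $wo$ is within $\varepsilon$ of the ray from $o$ to $(\xi_l)$. By the construction of $Q$, the points $wo$ are eventually within $3\varepsilon$ of $Q(\xi)$, or converge to $Q(\xi)$ if it is an end. Thus $Q(\xi)\in[o,\pi((\xi_l))]$ for every $o\in T$, which gives \eqref{eq:Q}.

The identity vertices $r_l\in S_{g_l}$ define a point or an end $r$ of $T_\omega$. Let $D\subset\partial F$ be clopen, proper and nonempty, and write $D_x=\lim g_l(D)$ and $D'_x=\lim g_l(\partial F\setminus D)$. The closed sets $Q(D_x)$ and $Q(D'_x)$ cover $\widehat T$, so they have a common point $o'$. Take $\xi_l\in g_l(D)$ and $\xi'_l\notin g_l(D)$ converging to points of $Q^{-1}(o')$. The line $(\xi_l,\xi'_l)$ passes within a bounded number of edges of $r_l$. So for every $o\in T$ one of the rays from $o$ to $(\xi_l)$ or $(\xi'_l)$ contains $r$ or ends at $r$. By \eqref{eq:Q} we get $\pi(r)\in[o,o']$ for all $o$, hence $o'=\pi(r)$.

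We have shown that exactly one fiber $X$ of $Q$ meets both $D_x$ and $D'_x$, and that $X$ does not depend on $D$. Right translation of $x$ only permutes the sets $D$ and preserves $L(T)$, so it preserves $X$. The stabilizer of $X$ in $F$ is trivial or cyclic \cite{Re12}. If it is trivial, then $X$ is finite \cite{CH14}. If it is cyclic, we replace $X$ by its two fixed points in $\partial F$. We set $\Psi(x)=([T],X)\in Y$. The conditions used above are Borel or analytic, so $\Psi$ is universally measurable.
\end{proof}

\subsection{Commuting subalgebras}

\begin{thm}\label{thm:reducible}
Let $G=\Gamma\times\Gamma$, let $e\in LG$ be a projection, and let $P\subset eLGe$ be nonamenable. Suppose that $P'\cap eLGe$ intertwines into neither $L(\Inn(F)\times\Gamma)$ nor $L(\Gamma\times\Inn(F))$. Then $P\prec L(H\times\Gamma)$ or $P\prec L(\Gamma\times H)$, where $H$ is the stabilizer of the conjugacy class of some proper free factor.
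\end{thm}

\begin{proof}
Suppose that the conclusion fails. By Popa's criterion there are unitaries $w_l\in P'\cap eLGe$ whose Fourier coefficients leave every finite subset of $\Out(F)$, in each of the two coordinates. Consider the $C^*$-algebra generated on $\ell^2G$ by the two regular representations $\lambda,\rho$ and by $C(\Omega\times\Omega)$. Let $(\mathcal K,\xi_0)$ be the GNS representation of a limit point of the functionals $\langle\,\cdot\,\hat w_l,\hat w_l\rangle$. The spectral measure of $C(\Omega\times\Omega)$ on $\mathcal K$ is carried by $\partial\Gamma\times\partial\Gamma$. Let $E$ be its image under $\Psi\times\Psi$. Then $E$ is covariant for $\lambda$ and commutes with $\rho$.

Let $\mathcal K_0$ be the closed span of $\lambda(G)\rho(G)\xi_0$. On each side $\xi_0$ gives the normal functional $\tau(e\,\cdot\,)$, so $\mathcal K_0$ is a normal $LG$-bimodule. Approximating elements of $P$ in $\|\cdot\|_2$ by elements of $\mathbb CG$ shows that $\xi_0$ is $P$-central. Let $\Phi$ denote compression to $\mathcal K_0$. If an operator $T$ commutes with $\rho(G)$, then by normality $\Phi(T)$ commutes with the right action of all of $LG$.

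Let $\mathcal O=G/G_0$ be an orbit in the copy of $\mathcal C$ belonging to one of the two coordinates, with spectral projections $e_c$, $c\in\mathcal O$. The operator
\[
V:\mathcal K_0\to\ell^2\mathcal O\otimes\mathcal K_0,\qquad V\xi=\sum_c\delta_c\otimes\Phi(e_c)^{1/2}\xi,
\]
is $LG$-bimodular, where $G$ acts diagonally on the left. The target carries a normal representation of $\ell^\infty(\mathcal O)\rtimes G=\langle LG,e_{LG_0}\rangle$, and $V\xi_0$ gives a normal $P$-central functional on it. Since $P\not\prec LG_0$ we have $V\xi_0=0$. Hence $\xi_0\in E(Y\times Y)\mathcal K$, and so $\mathcal K_0\subset E(Y\times Y)\mathcal K$.

Let $\mathcal A$ be the von Neumann algebra generated by $\lambda(G)$ and $E$ on $E(Y\times Y)\mathcal K$. Its commutant is the algebra of $G$-fixed points in the commutant $\mathcal B$ of $E$, and $\mathcal B$ has type I. If a group acts on a von Neumann algebra, and acts amenably on a central subalgebra, then averaging against asymptotically equivariant probability measures gives a conditional expectation onto the fixed points. We apply this first to $\Inn(F)^2$, which acts amenably on pairs of finite subsets of $\partial F$. We then apply it to the action of $\Out(F)^2$ on the resulting fixed point algebra, whose center contains the functions on $(\partial\FF)^2$. Thus $\mathcal A'$ is injective, and so is $\mathcal A$.

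Let $q\in\lambda(G)''\subset\mathcal A$ be the largest central projection on which $\lambda$ extends normally to $LG$. Then $q\mathcal K\supset\mathcal K_0$. Extend the homomorphism $LG\to q\mathcal Aq$ to a u.c.p.\ map $\phi:\mathcal B(\ell^2G)\to q\mathcal Aq$. The map $\Phi\circ\phi$ is $LG$-bimodular and its range commutes with the right action. Hence $T\mapsto\langle\phi(T)\xi_0,\xi_0\rangle$ is a $P$-central positive functional that extends $\tau(e\,\cdot\,)$. This contradicts the nonamenability of $P$.
\end{proof}

\section{The comultiplication}

For the rest of the proof we fix $k\geq4$ such that $\Aut(F_k)$ has property (T), and we assume $n\geq2k+1$. We set $M=L\Gamma$, and suppose that $p\in M$ is a nonzero projection such that
\[
N=pMp=L\Lambda
\]
for a countable group $\Lambda$ with canonical unitaries $v_s$. The comultiplication $v_s\mapsto v_s\otimes v_s$ of $N$ amplifies to a unital embedding $\Delta$ of $M$ into a corner of $M\ovt M$. For $K,H\leq\Gamma$ we write
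\[
z_\Delta(K,H)=z(\Delta(LK),H\times\Gamma).
\]
The comultiplication is invariant under the flip, so it does not matter which coordinate we use.

We need two known facts, which carry over to $\Delta$ by passing to corners. First, by \cite[Proposition 7.2]{IPV13} we have $z_\Delta(K,\{1\})=0$ if $K$ is infinite, and $z_\Delta(\Gamma,H)=0$ if $H$ has infinite index. Second, by \cite[Theorem 4.1]{DHI19}, if $z_\Delta(K,J)\neq0$ then there is a decreasing sequence of subgroups $\Lambda_l\leq\Lambda$ such that
\begin{equation}\label{eq:DHI}
LK\prec L\Lambda_l\ \text{ for all }l,\qquad (LJ)'\cap M\prec L\Big(\bigcup_lC(\Lambda_l)\Big).
\end{equation}

Fix a basis of $F$. Each $k$-element subset of it gives a copy of $\Aut(F_k)$ in $\Gamma$, which we call a \emph{block}. Blocks are conjugate and they generate $\Gamma$. Two blocks are \emph{disjoint} if the subsets are, and in that case they commute. Since $n\geq2k+1$, any two blocks are joined by a chain of consecutively disjoint blocks. Below, covariance refers to the right action of $\Gamma\times\Gamma$, which acts on index sets through the first coordinate.

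\begin{lem}\label{lem:chain}
Let $\mathcal D$ be a countable $\Gamma$-set. Suppose that for each block $K$ we have a covariant family of projections $f_d(K)\in\Delta(LK)'$, $d\in\mathcal D$, with bounded sum. If $f_d(K)\leq f_d(K')$ whenever $K$ and $K'$ are disjoint, then $f_d(K)=0$ for every $d$ with infinite orbit.
\end{lem}

\begin{proof}
The projection $f_d(K)$ does not depend on $K$, so it commutes with $\Delta(M)$. By Lemma~\ref{lem:z}(3) it is dominated by $z_\Delta(\Gamma,\Gamma_d)$.
\end{proof}

\begin{prop}\label{prop:nontrivial}
If $K$ is a block, then $z_\Delta(K,C(\gamma))\neq0$ for some $\gamma\in\Gamma\setminus\{1\}$.
\end{prop}

\begin{proof}
Suppose not. By Lemma~\ref{lem:z}(2), every $J$ with $z_\Delta(K,J)\neq0$ is then relatively icc.

Let $K'$ be a block disjoint from $K$. Lemma~\ref{lem:tree}, applied to a Cayley tree, gives $z_\Delta(K',\Inn(F))=0$. So Theorem~\ref{thm:reducible} applies to $\Delta(LK)$, and $z_\Delta(K,\Gamma_d)\neq0$ for some proper free factor system $d$. Define the complexity of a system as the sum of $2\operatorname{rank}(X)-1$ over its components $X$. It is bounded and strictly increasing under inclusion. Let $\mathcal D$ be the set of all systems whose complexity is the largest one for which such a $d$ occurs.

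Suppose that $d_1,\dots,d_r\in\mathcal D$ are distinct and that $z_\Delta(K,J)\neq0$ for $J=\bigcap_i\Gamma_{d_i}$. Every system $d$ with a finite $J$-orbit satisfies $z_\Delta(K,\Gamma_d)\neq0$. Hence the $d_i$ are maximal among such proper systems, and Lemma~\ref{lem:nonsporadic} bounds the number of nonsporadic $d_i$.

The sporadic $d_i$ correspond to distinct one-edge free splittings, on whose Bass--Serre trees the groups $\Gamma_{d_i}$ act. By Lemmas~\ref{lem:tree} and \ref{lem:z} there is a subgroup $J'\leq J$ with $z_\Delta(K,J')\neq0$ that fixes a vertex in each of these trees. Since $J'$ is relatively icc, Lemma~\ref{lem:sporadic} bounds their number as well.

Thus $r$ is bounded in terms of $n$, which means that $\sum_{d\in\mathcal D}z_\Delta(K,\Gamma_d)$ is bounded. These projections commute with $\Delta(LK')$, so $z_\Delta(K,\Gamma_d)\leq z_\Delta(K',\Gamma_d)$ by Lemma~\ref{lem:z}(3). All $\Gamma$-orbits in $\mathcal D$ are infinite, and Lemma~\ref{lem:chain} gives a contradiction.
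\end{proof}

\begin{prop}\label{prop:nonamenable}
If $K$ is a block, then $z_\Delta(K,J)\neq0$ for some $J\leq\Gamma$ with nonamenable centralizer.
\end{prop}

\begin{proof}
Suppose not. At almost every point, the set of $\gamma$ for which $z_\Delta(K,C(\gamma))$ takes the value $1$ is a subgroup of $\Gamma$. It is amenable, since $z_\Delta(K,C(X))=0$ for every finitely generated nonamenable $X\leq\Gamma$. By Lemma~\ref{lem:amenable} there are only countably many amenable subgroups $X$. Let $f_X(K)$ be the projection on which our subgroup equals $X$. These projections form a covariant partition of the identity.

Let $X^\flat$ denote the FC-center of $X$, and let $K'$ be disjoint from $K$. By Lemmas~\ref{lem:z} and \ref{lem:amenable} we have $f_X(K)\leq z_\Delta(K',C(\gamma))$ for $\gamma\in X^\flat$. So if $f_X(K)f_{X'}(K')\neq0$, then $X^\flat\subset X'$, and by symmetry $X'^\flat\subset X$.

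Let $h$ be the largest rank of a virtually abelian group $X$ with $f_X(K)\neq0$. If $X$ has rank $h$, the two inclusions force $X^\flat=X'^\flat$. For $W$ of rank $h$, the projections $\sum_{X^\flat=W}f_X(K)$ therefore satisfy the hypotheses of Lemma~\ref{lem:chain}. Hence whenever such a projection is nonzero, the normalizer of $W$ has finite index. By Lemma~\ref{lem:amenable} and since $\Gamma$ is icc, $W$ is trivial. So $h=0$ and $f_{\{1\}}(K)=1$, which contradicts Proposition~\ref{prop:nontrivial}.
\end{proof}

\begin{cor}\label{cor:seed}
If $K$ is a block, there is an infinite subgroup $\Sigma\leq\Lambda$ with $L\Sigma\prec L(\vC(K))$.
\end{cor}

\begin{proof}
Apply \eqref{eq:DHI} to the group $J$ of Proposition~\ref{prop:nonamenable}. Since $L(C(J))$ has no amenable direct summand, $\Sigma=C(\Lambda_l)$ is infinite for some $l$. Passing to relative commutants in $LK\prec L\Lambda_l$ \cite[Lemma 3.5]{Va08} gives $L\Sigma\prec(LK)'\cap M\subset L(\vC(K))$.
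\end{proof}

\section{Envelopes}

\subsection{Comparing subgroups of the two groups}

We now work on the $N$-$M$ bimodule $\HH=pL^2(M)$. For $\Sigma\leq\Lambda$ and $H\leq\Gamma$ we write $z(\Sigma,H)=z(L\Sigma,H)$. For $K\leq\Gamma$ we let $y(\Sigma,K)$ be the projection onto the closed span of the $L\Sigma$-$LK$ subbimodules of finite \emph{left} dimension. Lemma~\ref{lem:z} applies to $y$ with the two sides exchanged. In particular $y(\Sigma,K)y(\Sigma',K)=y(\Sigma\cap\Sigma',K)$.

\begin{lem}\label{lem:yz}
\begin{enumerate}
\item If $K\cap H$ has infinite index in $K$, then $y(\Sigma,K)z(\Sigma,H)=0$.
\item If $\Sigma'\leq\Sigma$, then $z(\Sigma,H)$ commutes with $y(\Sigma',K)$.
\item $z(\Sigma,H)$ commutes with $L(\vC(\Sigma))$, and $z(\Sigma,H)\leq y(\vC(\Sigma),C(H))$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $e\in(L\Sigma)'\cap\rho(K)'$ be a projection with $\Tr_\Sigma(e)<\infty$, and let $T\in(L\Sigma)'\cap\rho(H)'$ be positive with $S_H(T)$ bounded. The number $\Tr_\Sigma(e\rho_gT\rho_g^*e)$ does not depend on $g\in K$, and it is summable over $K/(K\cap H)$. Hence $eTe=0$.

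(2) If $K\cap H$ has infinite index in $K$, the two projections are orthogonal by (1). Otherwise $y(\Sigma',K)=y(\Sigma',K\cap H)$ is central in an algebra that contains $z(\Sigma,H)$.

(3) The first statement follows from Lemma~\ref{lem:z}(2). For the second we follow \cite[Lemma 3.5]{Va08}. The range of $z(\Sigma,H)$ is spanned by the entries of rows $\eta$ that satisfy $v_s\eta=\eta\,\theta(s)$ for $s\in\Sigma$, where $\theta$ is a unitary representation of $\Sigma$ in an amplification of $LH$. For fixed $\theta$, these rows form an off-diagonal corner of $L^2(\mathcal Q)$, where $\mathcal Q$ is the relative commutant of $\{v_s\oplus\theta(s)\}$ in an amplification of $M$. As $\mathcal Q$ is finite, cutting by its central projections writes this corner as a sum of $((L\Sigma)'\cap N)$-$L(C(H))$ bimodules of finite left dimension. The coordinate maps to $\HH$ are bimodular, and $(L\Sigma)'\cap N\subset L(\vC(\Sigma))$.
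\end{proof}

\begin{defn}
For $K,H\leq\Gamma$ we set
\[
Z(K,H)=\bigvee_{\Sigma\leq\Lambda}y(\Sigma,K)z(\Sigma,H).
\]
We say that $H$ \emph{envelops} $K$ if $Z(K,H)=1$.
\end{defn}

Informally, this says that subgroups of $\Lambda$ fit between $K$ and $H$. The projection $Z(K,H)$ is decreasing in $K$ and increasing in $H$, and it does not change on passing to finite index subgroups. We have $\rho_gZ(K,H)\rho_g^*=Z(gKg^{-1},gHg^{-1})$.

\begin{lem}\label{lem:Z}
We have $Z(K,H)Z(K,H')=Z(K,H\cap H')$. If the normalizer of $K$ is relatively icc, then $Z(K,H)\in\{0,1\}$ for every $H$.
\end{lem}

\begin{proof}
Put $a=y(\Sigma,K)z(\Sigma,H)$, $b=y(\Sigma',K)z(\Sigma',H')$ and $c=y(\Sigma'',K)z(\Sigma'',H\cap H')$, where $\Sigma''=\Sigma\cap\Sigma'$. By Lemmas~\ref{lem:z} and \ref{lem:yz},
\[
ab=z(\Sigma,H)\,y(\Sigma'',K)\,z(\Sigma',H')=z(\Sigma,H)\,c\,z(\Sigma',H').
\]
Since $z(\Sigma,H)$ commutes with $c$, the range of $ab$ lies in that of $Z(K,H\cap H')$. The product formula now follows as in Lemma~\ref{lem:z}(1).

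Each $Z(K,H)$ commutes with $\Lambda$, so it is right multiplication by a projection of $M$. It also commutes with $\rho(K\cap H)$, so by Lemma~\ref{lem:yz}(1) this projection lies in $L(\vC(K))$. As $H$ varies, these projections generate an abelian subalgebra of $L(\vC(K))$ that is invariant under conjugation by $\vC(K)$. An amenable conjugation invariant subalgebra of a group von Neumann algebra lies in the algebra of the amenable radical \cite{AHO25}. The amenable radical $X$ of $\vC(K)$ is normalized by a relatively icc group, so $X^\flat$ is trivial by Lemma~\ref{lem:amenable}. Then $X$ is finite, and hence $X=X^\flat$ is trivial.
\end{proof}

\subsection{Envelopes in \texorpdfstring{$\Aut(F_n)$}{Aut(Fn)}}

Fix $\Sigma\leq\Lambda$ and consider the commuting projections $z(\Sigma,\cdot)$. We call an element or a free factor $d$ of $F$ \emph{periodic} at a point if $z(\Sigma,\Gamma_d)$ takes the value $1$ there. In this subsection free factors are subgroups, not conjugacy classes.

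At almost every point the periodic elements form a subgroup $\Phi$. It is an increasing union of fixed subgroups of subgroups of $\Gamma$. These have rank at most $n$ \cite{DV96}, so by Takahasi's theorem the union stabilizes. Thus only countably many $\Phi$ occur, and we get a covariant partition of the identity $(f_\Phi)$. Lemmas~\ref{lem:z}(3) and \ref{lem:yz}(3) give $f_\Phi\leq z(\vC(\Sigma),\Gamma_\Phi)$. The pointwise stabilizer of $\Phi$ commutes with $\Inn(\Phi)$, so we also have $f_\Phi\leq y(\vC(\Sigma),\Inn(\Phi))$. Hence
\begin{equation}\label{eq:Phi}
f_\Phi\leq Z(\Inn(\Phi),\Gamma_\Phi).
\end{equation}

We call a periodic free factor \emph{absorbing} if it meets every periodic free factor nontrivially. Absorbing factors are closed under intersection and include $F$, so there is a smallest one. Let $f'_X$ be the projection on which the smallest one is $X$. As before,
\begin{equation}\label{eq:abs}
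f'_X\leq z(\vC(\Sigma),\Gamma_X).
\end{equation}

\begin{thm}\label{thm:envelopes}
\begin{enumerate}
\item[(a)] If $F=U_0*B_0$ with $U_0$ of rank three, and $w\in B_0$, then $\Gamma_w$ envelops $\Aut(U_0)$.
\item[(b)] If $A$ is a free factor of rank two, then $\Inn(A)$ envelops itself.
\end{enumerate}
\end{thm}

\begin{proof}
By covariance it suffices to prove (a) for one decomposition and (b) for one factor. Write $F=U*B$ with $K=\Aut(U)$ a block. By Lemma~\ref{lem:V}, the group $V=\vC(K)$ equals $\Inn(B)\rtimes\Aut(B)$ and commutes with $K$. It fixes the vertex $v_B$ of the Bass--Serre tree of $U*B$. The edges at $v_B$ are indexed by $b\in B$, and the stabilizer $V_b$ of such an edge consists of the elements of $V$ that fix $bUb^{-1}$ pointwise.

\emph{Step 1: if $z(\Sigma,V)\not\leq\bigvee_bz(\Sigma,V_b)$ for some $\Sigma\leq\Lambda$, then \textup{(a)} holds.} Let $f\neq0$ be the difference of these two projections. Suppose that $X$ is a free factor with $X\cap B=\{1\}$. The subtree spanned by $Xv_B$ has a finite nonzero number of edges at $v_B$. So $V\cap\Gamma_X$ is virtually contained in some $V_b$, and $fz(\Sigma,\Gamma_X)=0$. This shows that $B$ is absorbing on $f$. Hence $ff'_X\neq0$ for some free factor $X\leq B$.

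Since $f\leq y(\vC(\Sigma),K)$ by Lemma~\ref{lem:yz}(3), it follows from \eqref{eq:abs} that $Z(K,\Gamma_X)\neq0$. Move $k-3$ basis elements from $U$ to $B$ to obtain $F=U_0*B_0$. Then $\Aut(U_0)\leq K$, and $\Gamma_X$ envelops $\Aut(U_0)$ by Lemmas~\ref{lem:Z} and \ref{lem:V}. The same holds for the translates of $X$ under $\Aut(B_0)$ and for their finite intersections. As $X$ is a proper free factor of $B_0$, these intersections include all rank one free factors of $B_0$. This gives (a) for primitive $w$, and hence for all $w$.

\emph{Step 2: if $Z(\Inn(A),\Gamma_X)\neq0$ for free factors $A\lneq X\lneq F$ with $A$ of rank two, then \textup{(b)} holds.} The normalizer of $\Inn(A)$ is relatively icc by Lemma~\ref{lem:twists}, so $\Gamma_X$ envelops $\Inn(A)$. Translating by automorphisms that fix $A$ and intersecting, the same holds for the stabilizer of every rank three free factor that contains $A$.

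Extend a basis $a,b$ of $A$ by $x_1,\dots,x_m$. Let $H$ be the group of automorphisms that act trivially on $H_1(F;\mathbb Z/3\mathbb Z)$ and preserve $\langle A,w\rangle$ for
\[
w=x_i,\qquad w=x_ix_j\ (i\neq j),\qquad w=x_1ax_2,\qquad w=x_1bx_2 .
\]
Then $H$ envelops $\Inn(A)$. An element $\varphi\in H$ preserves $A$, and so $\varphi(w)\in AwA$ for these $w$. Writing $\varphi(x_i)=\alpha_ix_i\beta_i$, we get $\beta_i\alpha_j=1$ for $i\neq j$. After composing with an element of $\Inn(A)$, the automorphism $\varphi$ therefore fixes every $x_i$. The last two words then show that it fixes $a$ and $b$. So $H\leq\Inn(A)$, which proves (b).

\emph{Step 3: one of \textup{(a)} and \textup{(b)} holds.} By Corollary~\ref{cor:seed} there is an infinite $\Sigma$ with $z(\Sigma,V)\neq0$. By Step 1 and covariance we may assume that $z(\Sigma,V_1)\neq0$, where $V_1=\Aut(B)$. Choose $\Phi$ with $f_\Phi z(\Sigma,V_1)\neq0$. Then $\Phi$ is the fixed subgroup of a group $E\leq\Aut(B)$ with $z(\Sigma,E)\neq0$, and $E$ is infinite because $\Sigma$ is. So $\Phi=U*\Phi_B$, where $\Phi_B$ is a proper finitely generated subgroup of $B$.

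The group $\Phi_B$ is closed under roots, so it has infinite index in $B$. Hence $\Phi_B\cap b\Phi_Bb^{-1}$ is trivial for some $b\in B$. Let $c\in\Aut(B)$ be conjugation by $b$ on $B$, so that $\Phi\cap c(\Phi)=U$. Take a rank two free factor $A\leq U$. By \eqref{eq:Phi} and Lemma~\ref{lem:Z}, $\Gamma_\Phi$ envelops $\Inn(A)$. Since $c$ commutes with $\Inn(A)$, so does $\Gamma_{c(\Phi)}$, and hence so does $\Gamma_U$. Step 2 gives (b).

\emph{Step 4: \textup{(a)} and \textup{(b)} are equivalent.} Assume (a), and let $H$ be the pointwise stabilizer of $B_0$. Then $y(\Sigma,\Aut(U_0))z(\Sigma,H)\neq0$ for some $\Sigma$. By Lemmas~\ref{lem:yz}(1) and \ref{lem:V}, this projection is orthogonal to $z(\Sigma,\Gamma_w)$ for all $w\notin B_0$. So $f_{B_0}\neq0$, and (b) follows from \eqref{eq:Phi} and Step 2.

Assume (b), and take $A\leq B$. Then $y(\Sigma,\Inn(A))z(\Sigma,\Inn(A))\neq0$ for some $\Sigma$, which must be infinite. We have $\Inn(A)\leq V$, and $\Inn(A)\cap V_b$ is trivial for every $b$. So $z(\Sigma,\Inn(A))$ is dominated by $z(\Sigma,V)$ and orthogonal to every $z(\Sigma,V_b)$. Step 1 gives (a).
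\end{proof}

\section{Concentration of Fourier coefficients}\label{sec:heights}

Fix a free ultrafilter $\omega$. Elements $g\in\Gamma^\omega$ and $s\in\Lambda^\omega$ of the ultrapower groups define unitaries $u_g\in M^\omega$ and $v_s\in N^\omega$. Let $\PP\subset M^\omega$ be the von Neumann algebra generated by $M$ and all the $v_s$. The $v_s$ form an orthonormal basis for $p\PP p$ with its normalized trace, and $pL^2(\PP)$ is the closed span of the spaces $v_s\HH$.

\begin{lem}\label{lem:three}
Suppose that $g_1g_2=g_3$ in $\Gamma^\omega$. For $i=1,3$ suppose that $g_i\in K_i^\omega$, where $K_i\leq H_i\leq\Gamma$ and $H_i$ envelops $K_i$, and suppose that $H_1\cap H_3$ is finite. Assume also that either
\begin{enumerate}
\item $u_{g_2}\in\PP$, or
\item $g_2\in K_2^\omega$, where $K_2$ is enveloped by a group $H_2$ such that $H_1\cap H_2$ is finite.
\end{enumerate}
Then $u_{g_1}\in\PP$.
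\end{lem}

\begin{proof}
Call $\xi\in\HH$ \emph{$(\Sigma,K)$-finite} if there are $\eta_1,\dots,\eta_r\in\HH$ such that $\xi u_g\in\sum_j(L\Sigma)_1\eta_j$ for all $g\in K$. Here $(L\Sigma)_1$ is the unit ball. A bimodule of finite left dimension becomes finitely generated after cutting by central projections of $L\Sigma$ close to $1$. So the range of $y(\Sigma,K)$ has a dense subspace of such vectors.

Fix $\Sigma_1\leq\Lambda$ and put $z_1=z(\Sigma_1,H_1)$. We claim that for $i=3$, and also for $i=2$ in case (2),
\begin{equation}\label{eq:transverse}
z_1\leq Y_i:=\bigvee\{y(\Sigma,K_i)\mid\Sigma\cap\Sigma_1\text{ is finite}\}.
\end{equation}
Indeed, each projection $a=y(\Sigma,K_i)z(\Sigma,H_i)$ commutes with $Y_i$ by Lemma~\ref{lem:yz}(2). If $\Sigma\cap\Sigma_1$ is finite, then $a\leq Y_i$. If it is infinite, then $az_1=0$, because $z(\Sigma\cap\Sigma_1,H_1\cap H_i)=0$. In both cases $a(1-Y_i)z_1=0$. The join of these projections $a$ is $1$, so \eqref{eq:transverse} follows.

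Since $z_1$ commutes with $L\Sigma_1$ and $\rho(K_1)$, for a dense set of vectors $\xi$ in the range of $y(\Sigma_1,K_1)z_1$ we can write
\[
\xi u_{g_1}=\sum_{j=1}^rX_j\eta_j,\qquad X_j\in(L\Sigma_1)^\omega,\quad\eta_j\in z_1\HH .
\]
The element $X=X_j-E_\PP(X_j)$ lies in $(L\Sigma_1)^\omega$ and is orthogonal to every $v_s$, $s\in\Lambda^\omega$. Hence the largest $\Lambda$-Fourier coefficient of its representatives tends to $0$ along $\omega$. We claim that
\begin{equation}\label{eq:flat}
\langle X\eta u_{g_2},\xi u_{g_3}\rangle=0\qquad\text{for all }\eta\in z_1\HH .
\end{equation}

By \eqref{eq:transverse}, linearity and continuity, we may replace $\xi u_{g_3}$ by $X''\zeta''$, where $\zeta''\in\HH$ and $X''\in(L\Sigma_3)^\omega$ for a group $\Sigma_3$ with $\Sigma_1\cap\Sigma_3$ finite. Similarly we may replace $\eta u_{g_2}$ by $X'v_{s'}\zeta'$, where $\zeta'\in\HH$, $s'\in\Lambda^\omega$ and $X'\in(L\Sigma_2)^\omega$ with $\Sigma_1\cap\Sigma_2$ finite. Here $\Sigma_2$ is trivial in case (1), and $s'=1$ in case (2). Approximating $\zeta'\zeta''^*\in L^1(N)$ by elements of $\mathbb C\Lambda$, it suffices to show that $\tau_N(X''^*XX'v_s)=0$ for $s\in\Lambda^\omega$.

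For $x_i\in L\Sigma_i$ and $s\in\Lambda$ we have
\[
\tau_N(x_3^*x_1x_2v_s)=\sum_{s_1s_2s=s_3}x_1(s_1)x_2(s_2)\overline{x_3(s_3)} .
\]
In this sum a given $s_2$ occurs at most $|\Sigma_1\cap\Sigma_3|$ times, and a given $s_3$ occurs at most $|\Sigma_1\cap\Sigma_2|$ times. By the Cauchy--Schwarz inequality the sum is bounded by a constant times $\max_{s_1}|x_1(s_1)|\,\|x_2\|_2\|x_3\|_2$, uniformly in $s$. This proves \eqref{eq:flat}.

Let $e_\PP$ be the projection onto $L^2(\PP)$. By \eqref{eq:flat},
\[
\|\xi\|^2=\langle\xi u_{g_1}u_{g_2},\xi u_{g_3}\rangle=\langle e_\PP(\xi u_{g_1})u_{g_2},\xi u_{g_3}\rangle\leq\|e_\PP(\xi u_{g_1})\|\,\|\xi\| .
\]
Hence $\xi u_{g_1}\in L^2(\PP)$. Since $H_1$ envelops $K_1$, these vectors $\xi$ are total in $\HH$ as $\Sigma_1$ varies. So $pMu_{g_1}\subset\PP$, and $u_{g_1}\in\PP$ because $M$ is a factor.
\end{proof}

Fix a basis $a,b,x_1,\dots,x_m$ of $F$, and set $A=\langle a,b\rangle$. Let $\Pi\leq\Gamma$ be the group of automorphisms that fix $a$ and $b$ and have the form $x_i\mapsto w_ix_iw_i'$ with $w_i,w'_i\in A$. It commutes with $\Inn(A)$.

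\begin{prop}\label{prop:Pi}
We have $u_g\in\PP$ for every $g\in(\Pi\times\Inn(A))^\omega$.
\end{prop}

\begin{proof}
For $w\in A$, let $\sigma_1(w)$ and $\sigma_2(w)$ be the elements of $\Pi$ that multiply $x_1$, respectively $x_2$, on the left by $w$. Set $\sigma_3(w)=\sigma_1(w)\sigma_2(w)$ and $K_i=\sigma_i(A)$. Let $H_1$, $H_2$, $H_3$ be the groups that fix $a,b,x_3,\dots,x_m$ together with $x_2$, $x_1$, $x_2^{-1}x_1$ respectively. The pairs $(K_i,H_i)$ are conjugate, and $H_1\cap H_2=H_1\cap H_3=\{1\}$.

Apply Theorem~\ref{thm:envelopes}(a) to $U_0=\langle a,b,x_1\rangle$, with each of the complements $\langle x_2,\dots,x_m\rangle$ and $\langle x_2a,x_3b,x_4,\dots,x_m\rangle$. This shows that $H_1$ envelops $K_1$, and so $H_i$ envelops $K_i$ for each $i$. Case (2) of Lemma~\ref{lem:three} gives $u_g\in\PP$ for $g\in K_1^\omega$. The group $\Pi$ is a product of $2m$ conjugates of $K_1$, so the same holds for $g\in\Pi^\omega$.

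For $w\in A$, the product of $\iota_w$ with the element $x_i\mapsto w^{-1}x_iw$ of $\Pi$ lies in $\Aut(A)$. By Theorem~\ref{thm:envelopes}, $\Aut(A)$ is enveloped by $\Gamma_{x_2}$, and $\Inn(A)$ is enveloped by itself. These two envelopes intersect trivially, so case (1) of Lemma~\ref{lem:three} gives $u_g\in\PP$ for $g\in\Inn(A)^\omega$.
\end{proof}

\section{Superrigidity}

Let $\Gamma$ act diagonally on the left of $\mathcal L=L^2(M)p\otimes L^2(M)p$, and let $\Lambda$ act diagonally on the right. Let $\Tr$ be the trace on the commutant of this right action. For $K\leq\Gamma$ we let $q(K)$ be the join of the $K$-invariant projections of finite trace. By Popa's criterion, $q(K)=0$ if and only if there is a sequence $g_l\in K$ such that
\[
\sum_{s\in\Lambda}|\tau(v_s^*\,px u_{g_l}x'p)|^4\to0\qquad\text{for all }x,x'\in M .
\]
Equivalently, $q(K)=0$ if and only if $E_\PP(u_g)=0$ for some $g\in K^\omega$.

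\begin{lem}\label{lem:trace}
If $K\leq\Gamma$ is relatively icc and $q(K)\neq0$, then $p=1$ and $\Tr(q(K))=1$.
\end{lem}

\begin{proof}
Write $q=q(K)$. By Fell absorption, the left action of $M\otimes1$ and the diagonal action of $\Lambda$ make $\mathcal L$ a normal $M\ovt N^{\rm op}$-module. Its dimension is $\tau(p)\cdot\tau(p)^{-1}=1$. In particular, conjugation by $u_\gamma\otimes1$ is a mixing representation of $\Gamma$ on the $L^2$-space of $\Tr$.

Let $e,f$ be $K$-invariant projections of finite trace. The function $\gamma\mapsto\Tr(e(u_\gamma\otimes1)f(u_\gamma^*\otimes1))$ vanishes at infinity and is invariant under conjugation by $K$. It therefore vanishes for $\gamma\neq1$. So the projections $(u_\gamma\otimes1)q(u_\gamma^*\otimes1)$ are pairwise orthogonal. Their ranges span a submodule of dimension $\Tr(q)$, hence $\Tr(q)\leq1$.

It follows that $q\mathcal L\cong p_0L^2(N)$ as a right $N$-module, for a projection $p_0\in N$. Let $W\in L^2(M\ovt M)$ correspond to $p_0$, and let $\Delta_N$ be the comultiplication of $N$. Then $W=W\Delta_N(p_0)$, and for $g\in K$ we have $(u_g\otimes u_g)W=W\Delta_N(\theta_g)$ with $\theta_g$ a unitary of $p_0Np_0$. So $WW^*$ commutes with every $u_g\otimes u_g$, $g\in K$. Since $K$ is relatively icc, $WW^*$ is a nonzero scalar. Thus $W$ has full left support, and by finiteness it has full right support. Hence $p=1$ and $p_0=1$.
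\end{proof}

\begin{thm}\label{thm:main}
Let $n\geq9$, $\Gamma=\Aut(F_n)$, and suppose that $pL\Gamma p=L\Lambda$ for a nonzero projection $p$ and a countable group $\Lambda$. Then $p=1$, and there are an isomorphism $\delta:\Gamma\to\Lambda$, a character $\chi$ and a unitary $w$ such that $u_g=\chi(g)wv_{\delta(g)}w^*$ for all $g\in\Gamma$.
\end{thm}

\begin{proof}
The group $\Pi\times\Inn(A)$ is relatively icc by Lemma~\ref{lem:twists}, and $q=q(\Pi\times\Inn(A))$ is nonzero by Proposition~\ref{prop:Pi}. So $p=1$ and $\Tr(q)=1$.

Let $\Gamma_q$ be the stabilizer of $q$ for the diagonal action. If $K\leq\Gamma_q$ is relatively icc, then $q\leq q(K)$, and so $q=q(K)$ by Lemma~\ref{lem:trace}. Therefore $\Gamma_q$ contains the normalizer of each of its relatively icc subgroups. We use this three times.

First, $\Gamma_q$ contains $\Aut(A)$ and the signed permutations of the $x_i$, since these normalize $\Pi\times\Inn(A)$.

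Second, let $\Pi'\leq\Pi$ be defined by the condition $w_1=w_2$. The group $\Pi'\times\Inn(A)$ is relatively icc by Lemma~\ref{lem:twists}. It is normalized by the automorphism $x_1\mapsto x_2^{-1}x_1$, $x_2\mapsto x_2^{-1}$. Together with the signed permutations, this automorphism generates $\Aut(\langle x_1,\dots,x_m\rangle)$, which is thus contained in $\Gamma_q$.

Third, set $A'=\langle x_1,x_2\rangle$. By the first two steps, $\Gamma_q$ contains the group $\Theta(A*A')\rtimes(\Aut(A)\times\Aut(A'))$, in the notation of Lemma~\ref{lem:twists}. This group is relatively icc by that lemma, since no nontrivial element of $A*A'$ has a finite orbit under $\Aut(A)\times\Aut(A')$. It is normalized by the permutation that exchanges $a$ with $x_1$ and $b$ with $x_2$.

So $\Gamma_q$ contains all signed permutations of the basis and a Nielsen transformation, and hence $\Gamma_q=\Gamma$. Thus $q(\Gamma)\neq0$, which means that
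\[
\inf_{g\in\Gamma}\ \max_{s\in\Lambda}|\tau(u_gv_s^*)|>0 .
\]
By \cite[Theorem 3.1]{IPV13}, this condition implies that $\mathbb T\Gamma$ and $\mathbb T\Lambda$ are unitarily conjugate, which is the assertion.
\end{proof}

\begin{cor}\label{cor:sym}
For $n\geq9$ the factor $M=L(\Aut(F_n))$ has trivial fundamental group, and $\Out(M)\cong\mathbb Z/2\mathbb Z$.
\end{cor}

\begin{proof}
If the fundamental group were nontrivial, a proper corner of $M$ would be a group factor, contradicting Theorem~\ref{thm:main}. By the same theorem, every automorphism of $M$ is, modulo inner ones, given by a character and an automorphism of $\Gamma$. All automorphisms of $\Gamma$ are inner \cite{DF75}. Its only nontrivial character is the determinant, and this defines an outer automorphism of $M$ because $\Gamma$ is icc.
\end{proof}

\appendix
\section{Subgroups of \texorpdfstring{$\Aut(F_n)$}{Aut(Fn)}}

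\subsection{Virtual centralizers}

Recall that the FC-center $X^\flat$ of a group $X$ is the subgroup of elements with finite conjugacy class.

\begin{lem}\label{lem:amenable}
An amenable subgroup $X\leq\Gamma$ is finitely generated and virtually abelian. Every element of $X^\flat$ has a finite orbit under the normalizer of $X$.
\end{lem}

\begin{proof}
The first statement holds in $\Out(F_{n+1})\supset\Gamma$ by \cite{BFH,BFH04}. Let $X_0\cong\mathbb Z^h$ be a characteristic subgroup of finite index in $X$. If the normalizer had infinite image in $GL_h(\mathbb Z)$, this image would contain an element of infinite order. We would then obtain a solvable subgroup of $\Gamma$ that is not virtually abelian. So a finite index subgroup of the normalizer centralizes $X_0$, and hence fixes a nonzero power of each $\gamma\in X^\flat$. In a finitely generated FC-group the power maps are finite-to-one, which gives the second statement.
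\end{proof}

\begin{lem}\label{lem:V}
Let $F=U*B$ with both factors of rank at least two, and let $K=\Aut(U)$. The elements of $F$ with finite $K$-orbit are those of $B$. We have $\vC(K)=\Inn(B)\rtimes\Aut(B)$. This group commutes with $K$, and $K\vC(K)$ is relatively icc.
\end{lem}

\begin{proof}
A finite index subgroup $K_0\leq K$ contains the conjugations of $U$ by a finite index subgroup of $U$. The first statement follows from normal forms.

Suppose that $\varphi$ commutes with $K_0$. Then $\varphi(B)=B$, and $X=\varphi(U)$ is $K_0$-invariant. Take an element of $X$ whose normal form begins with $bu$, where $b\in B$ and $1\neq u\in U$. The group $X$ acts cofinitely on the subtree spanned by $Xv_B$. So the syllables that follow an initial $b$ in elements of $X$ lie in finitely many cosets of $U\cap b^{-1}Xb$. These syllables include all conjugates of $u$ by a finite index subgroup of $U$, which accumulate on all of $\partial U$. The free factor $U\cap b^{-1}Xb$ of $U$ is therefore all of $U$, and $X=bUb^{-1}$. Now $\iota_b^{-1}\varphi$ preserves $U$ and commutes with $K_0$, so it lies in $\Aut(B)$. The reverse inclusion, and the commutation with $K$, are clear.

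If $\varphi$ also commutes with a finite index subgroup of $\vC(K)$, then it fixes $B$ pointwise and preserves $U$. Hence $b=1$ and $\varphi=1$.
\end{proof}

\begin{lem}\label{lem:twists}
Let $F=U*\langle y_1,\dots,y_r\rangle$ with $U$ of rank at least two and $r\geq2$. Let $\Theta(U)$ be the group of automorphisms that fix $U$ pointwise and have the form $y_i\mapsto wy_iw_i$ with $w,w_i\in U$. Then $\vC(\Theta(U))=\Inn(U)$. In particular, $\Theta(U)\times\Inn(U)$ is relatively icc.
\end{lem}

\begin{proof}
An element $\varphi\in\vC(\Theta(U))$ commutes with those automorphisms for which $w$ and all $w_i$ lie in some finite index subgroup $U'\leq U$. By normal forms, the right multiplications of the $y_j$, $j\neq i$, by $U'$ have fixed subgroup $U*\langle y_i\rangle$. So $\varphi$ preserves these groups and $U$, and $\varphi(y_i)=\alpha_iy_i^{\pm1}\beta_i$ with $\alpha_i,\beta_i\in U$. Commutation with the right multiplications of $y_i$ shows that the sign is $+$ and that $\varphi=\iota_{\beta_i}^{-1}$ on $U'$. Commutation with the left multiplications shows that $\varphi=\iota_{\alpha_i}$ on $U'$. Hence $\alpha_i=\beta_i^{-1}=\alpha_1$ for all $i$, and $\varphi=\iota_{\alpha_1}$.
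\end{proof}

\subsection{Invariant free factor systems}

A proper free factor system is \emph{sporadic} if it is $\{[U],[B]\}$ with $F=U*B$, or $\{[U]\}$ with $F=U*\mathbb Z$. Such a system is the set of vertex groups of a unique one-edge free splitting.

\begin{lem}\label{lem:nonsporadic}
For $J\leq\Gamma$, the number of nonsporadic systems that are maximal among the proper free factor systems with finite $J$-orbit is bounded in terms of $n$.
\end{lem}

\begin{proof}
Given finitely many such systems $d_i$, pass to a finite index subgroup of $J$ that fixes all of them. By \cite{GH22} it acts on the hyperbolic free factor graph relative to $d_i$, and it contains an element that is fully irreducible relative to $d_i$. Moreover such elements are loxodromic on this graph, and all other elements are elliptic. By \cite{CU18} some single element $\varphi$ is loxodromic on all of these graphs.

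A rotationless power of $\varphi$ has at most $3n-3$ attracting laminations \cite{BH92,BFH}. Since $\varphi$ is fully irreducible relative to the nonsporadic system $d_i$, a relative train track representative that realizes $d_i$ has an exponentially growing top stratum. By \cite[Parts III and IV]{HM20}, the nonattracting subgroup system of the corresponding lamination is either $d_i$, or $d_i$ together with one cyclic subgroup. So each lamination accounts for at most $n+2$ of the systems $d_i$.
\end{proof}

\begin{lem}\label{lem:sporadic}
If $J\leq\Gamma$ is relatively icc, then the number of $J$-invariant one-edge free splittings in whose tree $J$ fixes a vertex is bounded in terms of $n$.
\end{lem}

\begin{proof}
Let $S$ be such a tree. Let $v$ be a fixed vertex with group $U$, and let $e$ be an oriented edge starting at $v$. Let $J_e$ be the stabilizer of $e$ in $J\Inn(F)$. For each finite index subgroup $J'\leq J_e$, the group $J'\Inn(U)$ contains a finite index subgroup of $J$.

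We claim that no $w\in F\setminus\{1\}$ has a finite $J_e$-orbit. Suppose that $J'$ fixes such a $w$. It suffices to find an automorphism $\psi\neq1$ that fixes $U$ pointwise and commutes with $J'$, since $\psi$ then lies in $\vC(J)$.

Suppose that $F=U*B$ with $B$ the group of the other end of $e$. Then $J'$ preserves $U$ and $B$, so it fixes a syllable $g\neq1$ of $w$. If $g\in B$ and $B$ is cyclic, let $\psi$ invert $B$. Otherwise let $\psi$ conjugate $B$ by $g$.

Suppose that $F=U*\langle t\rangle$ with $e=[v,tv]$. Elements of $J'$ preserve $U$ and the coset $tU$. They fix the path from $e$ to $we$, so they fix an edge $ge\neq e$ adjacent to $e$, and hence they fix $g$. If $g$ lies in $U$ or in $tUt^{-1}$, let $\psi(t)=gt$. Otherwise $g$ or $g^{-1}$ lies in $tU$, so that $F=U*\langle g\rangle$, and we let $\psi(g)=g^{-1}$. This proves the claim.

An oriented edge of a free splitting defines a proper nonempty clopen subset of $\partial F$. Two such sets \emph{cross} if all four intersections of the sets and their complements are nonempty. Since $F$ acts on $\partial F$ as a torsion-free convergence group, a proper nonempty clopen set has trivial stabilizer, and only finitely many of its translates cross a given one. By Dunwoody's construction, finitely many orbits of pairwise noncrossing sets are the edges of a free splitting. There are thus at most $3n-3$ such orbits, up to complements.

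Let $\mathcal B$ be the Boolean algebra of clopen sets with finite $J_e$-orbit. For proper nonempty $D,D'\in\mathcal B$, consider the elements $g\in F$ such that $gD'$ crosses $D$, or equals $D$ or its complement. They form a finite set that is invariant under a finite index subgroup of $J_e$, so by the claim only $g=1$ can occur. Hence a partition of $\partial F$ into sets from $\mathcal B$ has at most $3n-3$ pieces, and $|\mathcal B|\leq2^{3n-3}$.

Now join two of our splittings if they have crossing edges. If $S'$ is joined to $S$, then a finite nonzero number of edges of $S'$ cross $e$. These edges belong to $\mathcal B$, and each of them determines $S'$. So our graph has degree at most $2^{3n-3}$. Its independent sets have at most $3n-3$ elements, so its size is bounded in terms of $n$.
\end{proof}

\end{document}
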